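# Global exact boundary controllability of the one-dimensional Euler equations with large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Glass proved that the non-isentropic Euler equations can be steered to constant states by boundary controls when the initial state has small total variation. We remove the smallness assumption. In Eulerian coordinates with $1<\gamma<2$, every BV state that admits an entropy solution for some positive time can be driven exactly to every constant state. Any time $T>L/(|\bar v|+\bar c)$ suffices, where $\bar v$ and $\bar c$ are the velocity and sound speed of the target. In Lagrangian coordinates with $1<\gamma<5/3$, every constant state of sufficiently large entropy can be reached. The proof sends an accelerating shock through the gas and selects its path using Liouville's theorem.

## 1. Introduction

### 1.1 The problem

A state of a polytropic gas is $u=(\tau,v,P)\in\Omega=(0,\infty)\times\mathbb R\times(0,\infty)$, consisting of specific volume, velocity and pressure. For a fixed $\gamma>1$, put
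$$\rho=\frac1\tau,\quad E=\frac{v^2}2+\frac{P\tau}{\gamma-1},\quad S=\log(P\tau^\gamma),\quad c=\sqrt{\gamma P\tau},\quad C=\frac c\tau .$$
The Euler equations in Eulerian and Lagrangian coordinates are
$$\rho_t+(\rho v)_x=0,\qquad(\rho v)_t+(\rho v^2+P)_x=0,\qquad(\rho E)_t+(\rho Ev+Pv)_x=0,\tag{E}$$
$$\tau_t-v_y=0,\qquad v_t+P_y=0,\qquad E_t+(Pv)_y=0.\tag{L}$$
Their characteristic speeds are $v-c,\ v,\ v+c$ and $-C,\ 0,\ C$ respectively.

An *entropy solution* on an open set is a measurable function, with values in a compact subset of $\Omega$, that satisfies $\eta(u)_t+q(u)_x\le0$ in distributions for every smooth entropy pair with $\eta$ convex in the conserved variables. (For (L), replace $x$ by $y$.) This includes the conservation laws themselves.

A *trajectory* on $[0,T]$ is an entropy solution on $(0,T)\times(0,L)$ that belongs to
$$L^\infty(0,T;BV(0,L))\cap \mathrm{Lip}([0,T];L^1(0,L)).$$
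The Lipschitz bound follows from the BV bound and the equations. Trajectories can be concatenated in time. As in [8], no boundary condition is imposed: the controls are the boundary traces.

We call $u_0\in BV(0,L)$ *solvable* if it is the initial state of a trajectory on some time interval, however short. This is clearly necessary for any controllability statement, and it places no restriction on size. Indeed, for each compact $K\subset\Omega$ there is $\varepsilon_K>0$ such that every $u_0\in BV((0,L);K)$ whose individual jumps are smaller than $\varepsilon_K$ is solvable. Such a function has small variation on every sufficiently short interval, and Glimm's scheme [9] has finite speed of propagation, so it converges for a short time. In particular, **every continuous BV function $[0,L]\to\Omega$ is solvable**. Large jumps are also allowed, under the stability conditions of Schochet [17] and Lewicka [12].

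### 1.2 Previous results

To my knowledge, the best results for entropy solutions of (E) and (L) are those of Glass [8]. He assumes that
$$\|u_0-\bar u_0\|_\infty+TV(u_0)$$
is sufficiently small for some constant $\bar u_0$. He proves that (E) can then be driven to any constant state. For $\gamma<5/3$, he proves that (L) can be driven to a constant state $\bar u$ with $S(\bar u)>S(\bar u_0)$. The control time grows with the distance between the states. His earlier results on the isentropic system [7] also require small variation.

For general systems with small variation, Bressan and Coclite [3] proved asymptotic stabilization and gave a counterexample to exact controllability. Exact controllability results for entropy solutions exist for scalar laws [2, 11], Temple systems [1], and linearly degenerate systems with small data [15]. For classical solutions there are local results [6, 13] and global results between steady states [10].

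The obstacle for large data is that no global existence theorem is available. The large-data theorems for (L) require $(\gamma-1)TV(u_0)$ to be small [16, 18]. One therefore cannot wait for the waves to decay and then apply a local result.

### 1.3 New results

**Theorem 1.** *Let $1<\gamma<2$, let $u_0$ be solvable for (E), and let $\bar u\in\Omega$. For every*
$$T>\frac{L}{|\bar v|+c(\bar u)}$$
*there is a trajectory of (E) with $u(0)=u_0$ and $u(T)=\bar u$.*

Thus a state is controllable to constants if and only if it is solvable. The time does not depend on $u_0$. It involves the fastest characteristic speed of the target, so sonic targets and targets at rest are included. The range of $\gamma$ contains all classical ideal gases, for which $1<\gamma\le5/3$.

**Theorem 2.** *Let $1<\gamma<2$, let $u_0$ be solvable for (L), and let $\delta>0$.*

*(a) For every $\varepsilon>0$, some trajectory of (L) on $[0,\delta]$ takes $u_0$ to a state with constant velocity, constant pressure, and $TV(S)\le\varepsilon$.*

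*(b) Suppose that $\gamma<5/3$, or that $u_0\in C^\infty([0,L])$. There is a number $S_*=S_*(u_0,\delta)$ such that every constant state $\bar u$ with $S(\bar u)\ge S_*$ is reached exactly at every time $T\ge\delta+L/C(\bar u)$.*

Some lower bound on $S(\bar u)$ is necessary, because $S_t\ge0$ in (L).

The construction also shows that no bounded piece of continuous BV data can force blow-up in the Cauchy problem.

**Corollary 3.** *Let $1<\gamma<2$. Every continuous BV function $[0,L]\to\Omega$ has an extension to $\mathbb R$ for which (E) has an entropy solution on $(0,\infty)\times\mathbb R$ with uniformly bounded total variation. The same holds for (L).*

Finally, consider the isentropic systems, which consist of the first two equations of (E) or (L) with $P=\tau^{-\gamma}$. They include the shallow water equations.

**Theorem 4.** *The conclusion of Theorem 1 holds for the isentropic Eulerian system when $1<\gamma<3$. For the isentropic Lagrangian system with any $\gamma>1$, every solvable state can be driven to every constant state $\bar u$ in any time $T>L/C(\bar u)$.*

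These results do not contain all of [8]. For small data, Glass allows every $\gamma>1$ in (E), obtains an essentially optimal entropy condition in (L), and keeps the variation small. We do not settle his conjecture that his Lagrangian theorem fails for $\gamma>5/3$, and we do not claim that our control times are optimal.

### 1.4 Method

We send a shock across the interval so fast that it leaves before the local solution expires. If it accelerates sufficiently, the flow behind it is monotone in a suitable sense, whatever waves lie ahead (§2). Such a flow exists globally, with no restriction on its size (§3).

The acceleration must dominate the variation of the given solution along the shock path, which itself depends on the acceleration. Moreover, a BV function of two variables can have infinite variation along a given curve. Both difficulties are resolved in §5: the equation for the path is area preserving, and this yields a path with bounded total acceleration.

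In Lagrangian coordinates a large monotone entropy profile remains. Further strong shocks contract it geometrically, and one weak shock removes it (§7).

Several ingredients come from earlier work. Using strong shocks for control is a form of Coron's return method [5], used by Horsin [11] and Glass [7, 8]. Exchanging the roles of space and time is standard in control theory [13]. Backward compression waves, and the cancellation of entropy variations by a weak shock when $\gamma<5/3$, appear in [8]. Chen and Young [4] used monotone entropy profiles, Riccati equations for the wave gradients, and evolution in the space variable to construct large shock-free solutions; §3 is in that spirit.

## 2. Strong shocks

Sections 2–5 concern (L). Given $u\in\Omega$ and $s>C(u)$, the state $u^+=H(u,s)$ behind a shock that moves into $u$ with speed $s$ is
$$
\tau^+=\frac{(\gamma-1)\tau+2\gamma P/s^2}{\gamma+1},\qquad
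v^+=v+\frac{2(s\tau-\gamma P/s)}{\gamma+1},\qquad
P^+=\frac{2s^2\tau-(\gamma-1)P}{\gamma+1}.\tag{2.1}
$$
We write $C^+=C(u^+)$, and similarly for other quantities. These formulas give
$$C^+>s,\qquad \tau^++v^+/s=\tau+v/s.\tag{2.2}$$

Every convex entropy pair satisfies
$$s\big(\eta(u^+)-\eta(u)\big)-\big(q(u^+)-q(u)\big)\le0.\tag{2.3}$$
Indeed, the left side vanishes at $s=C(u)$. By the Rankine–Hugoniot relations, its derivative in $s$ is $\eta(U^+)-\eta(U)+D\eta(U^+)(U-U^+)\le0$, where $U$ denotes the conserved variables.

We say that a smooth curve of states $u^+(y)$ is *monotone* if
$$\frac{dS^+}{dy}\ge0,\qquad \frac{dv^+}{dy}\ge\frac1{C^+}\left|\frac{dP^+}{dy}\right|.\tag{M}$$

**Lemma 2.1.** *Let $1<\gamma<2$ and let $K\subset\Omega$ be compact. There are $s_0>\max_KC$ and $N,\kappa>0$ with the following property. If $u(y)\in K$ and $s(y)\ge s_0$ are smooth and*
$$(\log s)'\ge N|u'|,$$
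*then $u^+=H(u,s)$ satisfies (M), and $v^+-c^+\ge\kappa s$.*

*Proof.* Put $\ell=\log s$. As $s\to\infty$, uniformly on $K$, we have $C^+/s\to\sqrt{2\gamma/(\gamma-1)}$. Differentiating (2.1) gives
$$
\partial_\ell v^+-\frac{|\partial_\ell P^+|}{C^+}=\frac{2s\tau}{\gamma+1}\left(1-\sqrt{\frac{2(\gamma-1)}\gamma}+o(1)\right),\qquad \partial_\ell S^+=2+o(1),
$$
$$
|\nabla_uv^+|+\frac{|\nabla_uP^+|}{C^+}=O(s),\qquad|\nabla_uS^+|=O(1).
$$
Since $2(\gamma-1)<\gamma$, the chain rule gives (M) when $s_0$ and $N$ are large. Also,
$$v^+-c^+=\frac{s\tau}{\gamma+1}\left(2-\sqrt{2\gamma(\gamma-1)}+o(1)\right),$$
and $2\gamma(\gamma-1)<4$. ∎

## 3. The flow behind a shock

For smooth solutions of (L), the energy equation is equivalent to $S_t=0$. Set
$$\zeta=\frac{\gamma-1}{2\gamma},\qquad m=e^{S/(2\gamma)},\qquad z=\frac{2\sqrt\gamma}{\gamma-1}P^\zeta,\qquad k(z)=\frac{dz}{dP}=\frac{P^{\zeta-1}}{\sqrt\gamma}.$$
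Then $k>0$, $k'<0$, $C=1/(mk)$ and $c=\frac{\gamma-1}2mz$. The system becomes
$$z_y=-k(z)v_t,\qquad v_y=-m(y)^2k(z)z_t.\tag{3.1}$$
Where $m$ is constant, the Riemann invariants $R_\pm=v\pm mz$ are constant along the characteristics $dy/dt=\pm C$.

**Lemma 3.1.** *Let $\theta:\mathbb R\to\mathbb R$ and $u^+:\mathbb R\to\Omega$ be smooth, with $\theta'>0$, and put $s=1/\theta'$. Assume that $s<C^+$, that (M) holds, and that $s$ and $u^+$ are constant on $(-\infty,a]$ and on $[b,\infty)$. Let $D=\{t>\theta(y)\}$.*

*Then (L) has a smooth solution $w=(\tau,v,P)$ on $\overline D$ with $w(\theta(y),y)=u^+(y)$. It has the following properties.*

*(i) Its entropy is $S^+(y)$. Its values lie in a compact subset of $\Omega$, and its variation along every horizontal or vertical line is bounded. These bounds depend only on a compact subset of $\Omega$ containing the values of $u^+$.*

*(ii) We have $(v,P)=(v^+(b),P^+(b))$ for $a\le y\le b$ and*
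$$t\ge T_1:=\theta(b)+(b-a)/C^+(b).$$

*(iii) Suppose that $\gamma\le3$ and $v^+-c^+\ge\nu>0$. Then $v-c\ge\nu$ in $D$. Define the particle position $X$ by $dX=v\,dt+\tau\,dy$ and $X(\theta(b),b)=0$. Then $w$ equals a single constant on $\{t\ge T_2,\ X\le0\}$, where*
$$T_2=T_1+\frac d\nu,\qquad d=\int_a^b\left(\tau^++\frac{v^+}s\right)dy.$$

We call $w$ the *wake*. Note that
$$T_1\le\theta(a)+2(b-a)/\min s.\tag{3.2}$$

*Proof.* Take $m(y)=e^{S^+(y)/(2\gamma)}$, which is nondecreasing. Set $w=u^+(b)$ for $y\ge b$. We solve (3.1) with $\xi=-y$ as the evolution variable.

*Local existence.* In the coordinates $\xi$ and $r=t-\theta(y)$, we have a strictly hyperbolic system on $r\ge0$ with speeds $\theta'\pm mk$. Both speeds are positive at $r=0$, because $s<C^+$. Both unknowns are prescribed there, and the data are compatible to all orders. By the classical theory of the mixed problem [14], there is a unique local smooth solution. It continues as long as its values stay in a compact subset of $\{z>0\}$ and its first derivatives stay bounded. We now prove these bounds.

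*The solution for large $t$.* The constant pair $(v^+(b),z^+(b))$ solves (3.1). By finite speed of propagation, it equals $(v,z)$ for $y\le b$ and
$$t\ge\theta(b)+k(z^+(b))\int_y^bm(y')\,dy'.\tag{3.3}$$
Since $m\le m(b)$, this gives (ii).

*Gradient bounds.* Put
$$A=v_t+mz_t,\qquad B=v_t-mz_t,\qquad\mu=\frac{m'(y)}{2m}\ge0,\qquad\omega=-\frac{k'(z)}2>0.$$
Differentiating (3.1) in $t$ gives
$$A_\xi-(mkA)_t=\mu(B-A),\qquad B_\xi+(mkB)_t=\mu(A-B).$$
Since $(mk)_t=\omega(B-A)$, these equations are
$$
\begin{aligned}
(\partial_\xi-mk\,\partial_t)A&=(\mu+\omega A)(B-A),\\
(\partial_\xi+mk\,\partial_t)B&=(\mu+\omega B)(A-B).
\end{aligned}\tag{3.4}
$$
On $y=b$ we have $A=B=0$. Differentiating the boundary data along $t=\theta(y)$ and using (3.1), we find
$$(\theta'-mk)A=(v^+)'+\frac{(P^+)'}{C^+},\qquad(\theta'+mk)B=(v^+)'-\frac{(P^+)'}{C^+}.\tag{3.5}$$
By (M), the boundary values of $A$ and $B$ lie in some interval $[0,M]$.

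A linear system of two transport equations, with bounded coefficients and nonnegative off-diagonal coefficients, preserves nonnegativity. To see this, integrate along characteristics and apply Gronwall's lemma to the negative parts.

Apply this first to $(A,B)$, putting the terms containing $\omega$ on the diagonal. Both off-diagonal coefficients equal $\mu$, so $A,B\ge0$. Then apply it to $(M-A,M-B)$, whose off-diagonal coefficients are $\mu+\omega A\ge0$ and $\mu+\omega B\ge0$. We obtain
$$0\le A,B\le M,\qquad\text{and in particular}\qquad v_t\ge m|z_t|.\tag{3.6}$$

*Bounds on the state.* By (3.1) and (3.6), $z_y\le0$. Moving to the right at fixed $t$ until we meet $\partial D$ shows that $z\ge\min z^+>0$. Moving upward at fixed $y$ and using (3.3) and (3.6) gives
$$v^+(a)\le v\le v^+(b),\qquad z\le z^+(b)+\frac{v^+(b)-v^+(a)}{m(a)}.$$
Together with (3.1) and (3.6), these bounds control all first derivatives. Hence the solution is global.

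At fixed $y$, the function $v$ is monotone and $|z_t|\le v_t/m$. At fixed $t$, both $z$ and $m$ are monotone, and $|v_y|\le m|z_y|$. This proves (i). Note that the bounds in (i) do not involve $M$.

*Proof of (iii).* By (3.6), $(v-c)_t=v_t-\frac{\gamma-1}2mz_t\ge0$. Thus $v-c\ge\nu$ in $D$.

Let $\Gamma$ be the characteristic $dy/dt=-C$ issuing forward in time from $(\theta(a),a)$. At its starting point $X=-d$, and along it $dX/dt=v-c\ge\nu$. A point with $t\ge T_2$ and $X\le0$ therefore lies on or to the left of $\Gamma$. In particular it lies in $\{y\le a\}$, where $m$ is constant.

The backward characteristic of speed $-C$ from this point cannot cross $\Gamma$, so it meets $\partial D$ at some $y\le a$. Hence $R_-=v^+(a)-m(a)z^+(a)$ at the point. The forward characteristic of speed $C$ meets $y=a$ at a time at least $T_1$. Hence $R_+=v^+(b)+m(a)z^+(b)$, by (ii). These two values determine the state. ∎

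## 4. Attaching a wake to a weak solution

Fix a standard nonnegative mollifier $\varphi$ supported in the unit disc of $\mathbb R^2$, and let $\varphi_n=n^2\varphi(n\,\cdot)$. Let $K\subset\Omega$ be a compact box, let $u:\mathbb R^2\to K$ be measurable, and put $u_n=u*\varphi_n$.

Consider smooth increasing functions $\theta_n$, and write
$$s_n=1/\theta_n',\qquad u_n^-(y)=u_n(\theta_n(y),y).$$
We call $(\theta_n)$ *admissible for $u$* if the following conditions hold for large $n$, with $a,b,s_\pm$ independent of $n$.

* **(H1)** The sequence $\theta_n(a)$ is bounded, $0<s_-\le s_n\le s_+$, and $s_n>C(u_n^-)$. Both $s_n$ and $u_n^-$ are constant on $(-\infty,a]$ and on $[b,\infty)$.
* **(H2)** The curve $u_n^+=H(u_n^-,s_n)$ satisfies (M).
* **(H3)** For every smooth function $F$ on $\Omega$,
$$\int_{\mathbb R}\big|F(u)*\varphi_n-F(u_n)\big|(\theta_n(y),y)\,dy\longrightarrow0.$$

Lemma 3.1 then provides wakes $w_n$ on $D_n=\{t>\theta_n(y)\}$.

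**Proposition 4.1.** *Let $u$ be an entropy solution of (L) in an open set $O$, and let $(\theta_n)$ be admissible for $u$. Along a subsequence, $\theta_n\to\theta$ locally uniformly, and $w_n\to w$ almost everywhere in $D=\{t>\theta(y)\}$. The variation of $w(t,\cdot)$ is essentially bounded in $t$. The function*
$$\tilde u=w\ \text{ in }D,\qquad\tilde u=u\ \text{ outside }D$$
*is an entropy solution of (L) in $O\cup D$.*

*Proof.* The $\theta_n$ are uniformly bi-Lipschitz, and the $u_n^+$ take values in a fixed compact subset of $\Omega$. Extend each $w_n$ by a fixed constant outside $D_n$. By Lemma 3.1(i), these extensions take values in a fixed compact subset of $\Omega$ and are bounded in $BV_{\rm loc}(\mathbb R^2)$. Compactness and lower semicontinuity give the convergence and the variation bound. The limit $w$ is an entropy solution in $D$.

It remains to check the entropy inequality in $O$. Fix a convex pair $(\eta,q)$ and a test function $\phi\ge0$ supported in $O$. Define
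$$(\eta_n,q_n)=\begin{cases}(\eta(w_n),\,q(w_n))&\text{in }D_n,\\(\eta(u)*\varphi_n,\ q(u)*\varphi_n)&\text{outside }D_n.\end{cases}$$
This field converges boundedly and almost everywhere to $(\eta(\tilde u),q(\tilde u))$. Its divergence vanishes in $D_n$. For large $n$, its divergence is nonpositive on $\operatorname{supp}\phi\setminus\overline{D_n}$. Integrating by parts on each side of the curve and using (H3), we get
$$
-\iint(\eta_n\phi_t+q_n\phi_y)\le\int\phi(\theta_n(y),y)\left[\eta(u_n^+)-\eta(u_n^-)-\frac{q(u_n^+)-q(u_n^-)}{s_n}\right]dy+o(1).
$$
The bracket is nonpositive by (2.3). Let $n\to\infty$. ∎

## 5. Choosing the shock path

**Lemma 5.1.** *Let $g\ge0$ be smooth and compactly supported in $\mathbb R\times(a,b)$, with $\iint g\le G$. Let $I$ be a bounded interval of positive length, and let $\ell_0\in\mathbb R$. The system*
$$\theta'(y)=e^{-\ell(y)},\qquad\ell'(y)=g(\theta(y),y)\tag{5.1}$$
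*has a solution on $\mathbb R$ with $\theta(a)\in I$ and*
$$\ell_0\le\ell\le\ell_0+G/|I|+2.$$

*Proof.* Since $g$ is bounded, all solutions are global. The vector field is divergence free in $(\theta,\ell)$, so its flow preserves area.

Put $R=G/|I|+1$, and take initial values at $y=a$ in the rectangle $Q=I\times[\ell_0,\ell_0+R]$. Its area exceeds $G$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,\ell_0+R]$ and $\chi=1$ on $[\ell_0+R+1,\infty)$. Integrate over the initial values and, for each $y$, change variables by the flow:
$$
\int_Q\chi(\ell(b))=\int_a^b\!\!\int_Q\chi'(\ell(y))\,g(\theta(y),y)\;dy
\le\int_a^b\!\!\iint_{\mathbb R^2}\chi'(\ell)\,g(\theta,y)\,d\ell\,d\theta\,dy\le G.
$$
Hence some solution starting in $Q$ has $\chi(\ell(b))<1$, so that $\ell(b)<\ell_0+R+1$. Since $\ell$ is nondecreasing and is constant on each side of $[a,b]$, this solution has the required bounds. ∎

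**Proposition 5.2.** *Let $1<\gamma<2$. Let $u\in BV_{\rm loc}(\mathbb R^2;K)$ be constant outside a compact subset of $\mathbb R\times(a,b)$, and let $I$ be as above. For every $\lambda\ge\max(s_0,1)$, there is a sequence $(\theta_n)$ admissible for $u$ with*
$$\theta_n(a)\in I,\qquad s_n\ge\lambda,\qquad v_n^+-c_n^+\ge\kappa\lambda.$$

*Proof.* Choose a smooth, compactly supported $\psi\ge0$ with $\psi\ge1$ on the unit disc. Put $h_n=|Du|*\big(n^2\psi(n\,\cdot)\big)$. For large $n$, this function is supported in $\mathbb R\times(a,b)$, and its integral is finite and independent of $n$.

If $\Delta$ is the disc of radius $1/n$ centered at $(t,y)$, then $h_n(t,y)\ge n^2|Du|(\Delta)$. Consequently
$$|\nabla u_n|\le N_1h_n,\qquad|F(u)*\varphi_n-F(u_n)|\le\frac{N_F}n\,h_n,\tag{5.2}$$
with constants independent of $n$. For the second estimate, the left side is bounded by a constant times $n^2\int_\Delta|u-u_\Delta|$, where $u_\Delta$ is the mean of $u$ on $\Delta$. By the BV Poincaré inequality, this is at most a constant times $n|Du|(\Delta)$.

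Apply Lemma 5.1 with $g=2NN_1h_n$ and $\ell_0=\log\lambda$. We obtain $\theta_n$ and $s_n=e^{\ell_n}$ with $\lambda\le s_n\le s_+$, where $s_+$ does not depend on $n$. Thus (H1) holds.

Since $\theta_n'\le1$, we have
$$N|(u_n^-)'|\le2NN_1h_n(\theta_n(y),y)=\ell_n'.$$
Lemma 2.1 now gives (H2) and the bound on $v_n^+-c_n^+$.

Finally,
$$\int h_n(\theta_n(y),y)\,dy=\frac{\ell_n(b)-\ell_n(a)}{2NN_1}$$
is bounded in $n$. So (5.2) gives (H3). ∎

## 6. Proof of Theorem 1

We first record the elementary moves between constant states.

**Lemma 6.1.** *(a) For (E), two constant states with the same $P$ and the same $v\neq0$ are joined by a trajectory in time $L/|v|$.*

*(b) For (E) or (L), let $u',u''$ have the same $S$ and the same $R_-$ (respectively $R_+$). Let $\Lambda$ be the third (respectively first) characteristic speed. If $\Lambda(u')$ and $\Lambda(u'')$ have the same sign and modulus at least $\lambda>0$, then $u'$ can be driven to $u''$ in time $L/\lambda$.*

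*Proof.* For (a), let a contact discontinuity cross the interval.

For (b), the states lie on one simple-wave curve, along which $\Lambda$ is strictly monotone. By reflection, assume $\Lambda>0$. If $\Lambda(u'')<\Lambda(u')$, use the rarefaction fan centered at time $0$ and position $0$. If $\Lambda(u'')>\Lambda(u')$, use the compression fan that focuses at time $L/\Lambda(u')$ and position $L$. Both fans are locally Lipschitz solutions in the open rectangle, with bounded variation in space. ∎

By the symmetry $(x,v)\mapsto(L-x,-v)$, we may assume $\bar v\ge0$. Write $\bar c=c(\bar u)$. Let $u$ be a trajectory on $[0,\delta]$ starting from $u_0$. Decrease $\delta$ so that
$$\delta<T-L/(\bar v+\bar c).$$

**Step 1: Lagrangian coordinates.** We use Wagner's equivalence [19]: the bi-Lipschitz change of variables $dy=\rho\,dx-\rho v\,dt$ transforms entropy solutions of (E) into entropy solutions of (L), and conversely. This is a local statement. It rests on the identity
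$$\eta\,dx-q\,dt=\tau\eta\,dy-(q-v\eta)\,dt$$
and the fact that $\eta\mapsto\tau\eta$ identifies the convex entropies of the two systems.

The rectangle $(0,\delta)\times(0,L)$ becomes the Lipschitz domain
$$O=\{0<t<\delta,\ y_0(t)<y<y_1(t)\},$$
where $y_0,y_1$ are Lipschitz. Let $x=X^0(t,y)$ be the inverse change of variables, so that $dX^0=v\,dt+\tau\,dy$.

The transformed solution, still called $u$, belongs to $BV(O)$. Extend it by a constant outside $O$. The extension belongs to $BV_{\rm loc}(\mathbb R^2;K)$ for some compact box $K$.

**Step 2: the shock.** Choose $a<\min y_0$, $b>\max y_1$ and $I=[\delta/8,\delta/4]$. Apply Propositions 5.2 and 4.1 with $\lambda$ large.

By (2.2), the number $d$ in Lemma 3.1(iii) is at most $(b-a)\max_K(\tau+|v|)$. By (3.2), for all large $\lambda$ we therefore have, uniformly in $n$,
$$T_2\le\delta/4+O(1/\lambda)\le\delta/2.$$

The position functions $X_n$ of the wakes are uniformly Lipschitz. Along a subsequence they converge to a Lipschitz function $X$ on $\overline D$, with $dX=v\,dt+\tau\,dy$ and $X(\theta(b),b)=0$. Passing to the limit in Lemma 3.1(iii), we find that $v-c\ge\kappa\lambda$ in $D$, and that for some constant state $u_*$,
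$$w=u_*\quad\text{on }\{t>\delta/2,\ X<0\}.\tag{6.1}$$

**Step 3: return to Eulerian coordinates.** Write the shock as $y=\sigma(t)$, where $\sigma=\theta^{-1}$ and $\sigma'\ge\lambda$. Take $\lambda$ larger than the Lipschitz constants of $y_0$ and $y_1$. The shock then meets these two curves at unique times $t_0$ and $t_1$, with
$$0<\theta(a)<t_0<t_1<\theta(b)<\delta.$$

The function $\tilde u$ satisfies $\tau_t=v_y$ in the simply connected set $O$, so $v\,dt+\tau\,dy$ has a Lipschitz potential there. This potential differs by a constant from $X$ in $O\cap D$, and by a constant from $X^0$ in $O\setminus\overline D$. Hence there is a number $x_*$ with $X+x_*=X^0$ along the shock for $t_0\le t\le t_1$.

Put $x_s(t)=X(t,\sigma(t))+x_*$. This function is strictly increasing, because $v>0$ in $D$. It satisfies $x_s(t_0)=0$ and $x_s(t_1)=L$. In particular,
$$x_*=x_s(\theta(b))>L.$$

The map $(t,y)\mapsto(t,X+x_*)$ takes $D$ onto $\{x<x_s(t)\}$. The map $(t,y)\mapsto(t,X^0)$ takes $O\setminus D$ onto the part of the original rectangle where $x\ge x_s(t)$. Together they form a locally bi-Lipschitz homeomorphism from $O\cup D$ onto an open set containing $(0,\infty)\times(0,L)$.

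Transporting $\tilde u$ by this map gives an entropy solution of (E) on that half-strip, with uniformly bounded variation in $x$. It agrees with the original trajectory for $t<t_0$. By (6.1) and $x_*>L$, it equals $u_*$ for $t>\delta/2$. We have thus reached a constant state, with velocity $V\ge\kappa\lambda$.

**Step 4: reaching the target.** We claim that $u_*$ can be driven in time $6L/V$ to any constant state $u^\sharp$ with the same velocity $V$. Let $z_*$ and $z^\sharp$ correspond to the two pressures.

First use Lemma 6.1(a) to make $m$ very small at fixed velocity and pressure. Next use Lemma 6.1(b) for the two moves
$$(v,z):\quad(V,z_*)\ \longrightarrow\ \left(V+\tfrac m2(z^\sharp-z_*),\ \tfrac12(z_*+z^\sharp)\right)\ \longrightarrow\ (V,z^\sharp).$$
The first preserves $R_-$ and the second preserves $R_+$. For small $m$, all characteristic speeds involved exceed $V/2$. A second use of Lemma 6.1(a) sets the density. The total time is at most $(1+2+2+1)L/V$, which proves the claim.

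Take $\lambda$ so large that $V>\bar v$ and $6L/V\le\delta/2$. Choose $u^\sharp$ with velocity $V$, entropy $S(\bar u)$ and sound speed $\bar c+\frac{\gamma-1}2(V-\bar v)$. It has the same $R_-$ as $\bar u$, and a larger third characteristic speed. By Lemma 6.1(b), it can be driven to $\bar u$ in time $L/(\bar v+\bar c)$.

The total time is at most $\delta+L/(\bar v+\bar c)<T$. We keep the state equal to $\bar u$ for the remaining time. ∎

## 7. Proof of Theorem 2

Take $a=-1$ and $b=L+1$. Fix $\lambda_0$ with $(5L+4)/\lambda_0\le\delta/2$. By an *equilibrium* we mean a state on $(0,L)$ with constant $v$ and $P$, and with bounded monotone $S$.

**Step 1: reaching an equilibrium.** Take a trajectory from $u_0$ on $[0,\delta']$, with $\delta'\le\delta/4$. Extend it by a constant outside $O=(0,\delta')\times(0,L)$. Apply Propositions 5.2 and 4.1 with $I=[\delta'/4,\delta'/2]$ and $\lambda$ large.

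By (3.2), we have $0<\theta(a)<\theta(b)<\delta'$ and $T_1<\delta'$. So $O\cup D$ contains $(0,\infty)\times(0,L)$, and $\tilde u$ is a trajectory from $u_0$. By Lemma 3.1(i)–(ii) and Helly's theorem, its state at time $\delta'$ is an equilibrium with nondecreasing $S$.

Before continuing, we explain how Proposition 4.1 applies to an equilibrium. Extend it to $\mathbb R$ by its end values. The flux of (L) depends only on $(v,P)$, hence so does every entropy flux. The extension is therefore a stationary entropy solution in $O=\mathbb R^2$.

Its mollifications $u_n=(\tau_n(y),v,P)$ have monotone $\tau_n$, with the same bounds as $\tau$. Condition (H3) holds for any choice of curves, by dominated convergence. We take $\theta_n(a)=0$. If the speeds $s_n$ satisfy (H1)–(H2), we obtain a trajectory to a new equilibrium, whose entropy is $\lim S(u_n^+)$. By (3.2),
$$\text{this takes time at most }2(L+2)/s_-,\quad\text{and afterwards }C\ge s_-.\tag{7.1}$$
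The last assertion holds because $C$ decreases with $S$ at fixed pressure, and $C_n^+(b)>s_-$.

**Step 2: contracting the entropy profile.** Start from an equilibrium with nondecreasing $S$, or equivalently nondecreasing $\tau$. Choose
$$s_n=\lambda\,\tau_n^{-2/3}.$$
By (2.1), the state behind the shock is then a function of $\tau$ alone. As $\lambda\to\infty$, uniformly for $\tau$ between its bounds,
$$
\frac{dv^+}{d\tau}=\frac{2s}{3(\gamma+1)}(1+o(1)),\qquad
\frac1{C^+}\left|\frac{dP^+}{d\tau}\right|=\frac{2s}{3(\gamma+1)}\left(\sqrt{\frac{\gamma-1}{2\gamma}}+o(1)\right),
$$
$$\frac{dS^+}{d\log\tau}=\gamma-\frac13+o(1).$$
So (H1)–(H2) hold for large $\lambda$. Ahead of the shock, $dS=\gamma\,d\log\tau$. Hence, for large $\lambda$,
$$0\le\frac{dS^+}{dS}\le1-\frac1{4\gamma}.\tag{7.2}$$

The new equilibrium again has nondecreasing entropy, and its variation has been multiplied by at most $1-1/(4\gamma)$. Finitely many repetitions make this variation as small as we wish. By (7.1), each repetition can be made arbitrarily short, and the final values of $C$ arbitrarily large.

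Thus, by time $\delta/2$, we reach an equilibrium with $TV(S)\le\varepsilon$ and $C\ge\lambda_0$. This proves (a).

**Step 3: removing the remaining variation when $\gamma<5/3$.** The last shock enters from the other side. After the reflection $(y,v)\mapsto(L-y,-v)$, we may assume that $S$ is nonincreasing and that the shock moves to the right.

Write $P^+=(1+p)P$ with $p>0$. Formula (2.1) gives
$$s=C\sqrt{1+(1-\zeta)p},\qquad\frac{\tau}{\tau^+}=\frac{1+(1-\zeta)p}{1+\zeta p}.$$
The entropy jump is
$$\Sigma(p)=\log(1+p)-\gamma\log\frac{1+(1-\zeta)p}{1+\zeta p}.$$
It is a diffeomorphism of $(0,\infty)$ onto itself, since $\Sigma(0)=0$, $\Sigma(\infty)=\infty$, and
$$\Sigma'(p)=\frac1{1+p}-\frac1{1+p+\zeta(1-\zeta)p^2}>0.$$

Consider the shocks with fixed $(v,P)$ ahead and fixed entropy $S_*$ behind, and put $m_*=e^{S_*/(2\gamma)}$. From $(v^+-v)^2=(P^+-P)(\tau-\tau^+)$ we obtain
$$v^+=v+\frac{m_*P^\zeta}{\sqrt\gamma}\,\frac{p\,(1+p)^{\zeta-1/2}}{\sqrt{1+\zeta p}},\qquad C^+=\frac{\sqrt\gamma}{m_*}\big((1+p)P\big)^{1-\zeta}.$$
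Along this family,
$$
\begin{aligned}
C^+\frac{dv^+}{dP^+}&=\sqrt{\frac{1+p}{1+\zeta p}}\left[1-\frac{(\frac12-\zeta)p}{1+p}-\frac{\zeta p}{2(1+\zeta p)}\right]\\
&=1+\frac{(1-\zeta)(1-5\zeta)}8\,p^2+O(p^3).
\end{aligned}
$$
The condition $\gamma<5/3$ is equivalent to $\zeta<1/5$. So there is $p_*>0$, depending only on $\gamma$, such that this expression exceeds $1$ on $(0,p_*]$.

Carry out Step 2 with $\varepsilon=\Sigma(p_*)/2$. Set $S_*=\inf S+\Sigma(p_*)$, and define $p_n(y)$ by
$$\Sigma(p_n(y))=S_*-S(u_n(y)).$$
Then $p_n$ is smooth and nondecreasing, with values in a fixed compact subset of $(0,p_*]$. The corresponding speeds satisfy (H1) with $s_-=\lambda_0$. The computation above gives (H2), with $S(u_n^+)\equiv S_*$.

By (7.1), in time at most $2(L+2)/\lambda_0$ we reach a constant state with entropy $S_*$ and $C\ge\lambda_0$.

**Step 3′: smooth data with $\gamma<2$.** In this case no mollification is needed. Take a classical local solution, and extend it to a smooth function $\mathbb R^2\to K$ that is constant outside a compact subset of $\mathbb R\times(a,b)$. In Step 1, choose a smooth, large, nondecreasing $s$, constant on each side of $[a,b]$, with $(\log s)'\ge2N\sup|\nabla u|$ on the projection of that compact set to the $y$-axis.

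Lemmas 2.1 and 3.1 apply directly. They give an equilibrium whose entropy is the restriction of a smooth function on $\mathbb R$, constant on each side of $[a,b]$. Use this extension in Step 2. By (7.2), we can arrange $\sup|S'|\le\varepsilon$.

Now reflect as in Step 3. Define $p(y)$ by $\Sigma(p)=S_*-S(y)$, choosing $S_*$ so that $p(b)=1$. Condition (M) may fail, but the wake still exists on $a\le y\le b$ when $\varepsilon$ is small. To see this, normalize the state ahead of the shock at $y=b$ to $(1,0,1)$, using the symmetries
$$v\mapsto v+\text{const},\qquad(t,\tau,v,P)\mapsto(t/\alpha,\ \beta\tau/\alpha,\ \beta v,\ \alpha\beta P),\quad\alpha,\beta>0.$$
All constants below then depend only on $\gamma$ and $L$.

We have $\mu=0$, and by (3.5) the boundary values of $A$ and $B$ are $O(\varepsilon)$. As long as $|A|,|B|\le\sqrt\varepsilon$, equation (3.1) keeps $(v,z)$ within $O(\sqrt\varepsilon)$ of its value at $y=b$. Equation (3.4) then gives $|A|,|B|=O(\varepsilon)$. For small $\varepsilon$, the solution therefore continues to $y=a$.

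The proof of Lemma 3.1(ii) still applies, so the conclusion of Step 3 holds.

**Step 4: reaching the target.** Let $S(\bar u)\ge S_*$. If the inequality is strict, send one shock of constant strength $p=\Sigma^{-1}(S(\bar u)-S_*)$ across the interval. This takes time at most $L/\lambda_0$ and increases $C$.

The entropy now equals $S(\bar u)$. Apply Lemma 6.1(b) three times:
$$(R_-,R_+)\longrightarrow(R_-,W)\longrightarrow(\bar R_-,W)\longrightarrow(\bar R_-,\bar R_+).$$
For $W$ large, we have $C\ge\lambda_0$ during the first two moves and $C\ge C(\bar u)$ during the third. The total time is at most
$$\frac\delta2+\frac{2(L+2)+3L}{\lambda_0}+\frac L{C(\bar u)}\le\delta+\frac L{C(\bar u)}.$$
This proves (b). ∎

## 8. Proofs of Corollary 3 and Theorem 4

**Proof of Corollary 3.** By Wagner's equivalence, it suffices to treat (L). Extend the data to a continuous BV function on $\mathbb R$ that equals one constant outside a bounded interval. As explained in §1.1, there is a BV entropy solution on $(0,\delta)\times\mathbb R$. For suitable $a,b$, it equals that constant when $y\notin[a+1,b-1]$.

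Extend it by the same constant for $t\notin(0,\delta)$. The result is an entropy solution in
$$O=\mathbb R^2\setminus\big(\{0,\delta\}\times[a+1,b-1]\big).$$
Apply Propositions 5.2 and 4.1, choosing $I$ and $\lambda$ so that $0<\theta<\delta$ on $[a,b]$. Then $O\cup D$ contains $\{t>0\}$. The function $\tilde u$ has uniformly bounded variation in $y$, and its initial values on $[a,b]$ are unchanged. ∎

**Proof of Theorem 4.** Now $S\equiv0$. For $s>C(u)$, the state $H(u,s)$ is defined by
$$(\tau^+)^{-\gamma}-\tau^{-\gamma}=s^2(\tau-\tau^+),\qquad0<\tau^+<\tau,\qquad v^+=v+s(\tau-\tau^+).$$
Strict convexity of the pressure gives existence, uniqueness and (2.2). The proof of (2.3) is unchanged.

As $s\to\infty$, uniformly on compact sets, $\tau^+\to0$ and $P^+\sim s^2\tau$. Hence $C^+/s\to\infty$ and $c^+=o(s)$. With $\ell=\log s$, differentiation gives
$$\big(s^2-(C^+)^2\big)\,d\tau^+=2s^2(\tau-\tau^+)\,d\ell+(s^2-C^2)\,d\tau,$$
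so the derivatives of $\tau^+$ in $(\ell,u)$ tend to zero. It follows that
$$\partial_\ell v^+=s(\tau+o(1)),\qquad\nabla_uv^+=O(s),\qquad\frac{|\nabla_{\ell,u}P^+|}{C^+}=o(s),\qquad v^+-c^+=s(\tau+o(1)).$$
Thus Lemma 2.1 holds for every $\gamma>1$, and §§3–5 apply with $m=1$.

In Lagrangian coordinates, Step 1 of §7 already reaches a constant state, in arbitrarily short time and with $C$ arbitrarily large. The three simple waves in Step 4 of §7 complete the proof.

In Eulerian coordinates with $\gamma<3$, Steps 1–3 of §6 reach a constant state with $v-c\ge\kappa\lambda$, in arbitrarily short time. In particular $R_+\ge\kappa\lambda$. Use Lemma 6.1(b) for the moves
$$(R_-,R_+)\longrightarrow(\bar R_-,R_+)\longrightarrow(\bar R_-,\bar R_+).$$
The first characteristic speed equals $\frac{\gamma+1}4R_-+\frac{3-\gamma}4R_+$. At both ends of the first move it tends to $+\infty$ with $\lambda$, so that move takes arbitrarily little time. For large $\lambda$, the second move takes time $L/(\bar v+\bar c)$. ∎
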